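\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Conf}{Conf}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
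\numberwithin{equation}{section}

\begin{document}

\title[Algebraic actions of the tame automorphism group]{Classification of algebraic actions\\ of the tame automorphism group of affine space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the group of tame polynomial automorphisms of $\C^n$ with Jacobian $1$, where $n\geq 3$. We classify, up to birational conjugacy and in all dimensions, the actions of $G$ on algebraic varieties whose restriction to $\SL_n(\C)$ is algebraic. Besides the natural bundles over configuration spaces, the list contains new actions, which come from the homotopy invariance of $K_2$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

In 1965, I.~R.~Shafarevich \cite{Sh} proposed to treat the group $\Aut(\C^n)$ of polynomial automorphisms, and its subgroup $\SAut(\C^n)$ of automorphisms with Jacobian $1$, as infinite-dimensional algebraic groups (ind-groups). A basic problem about an algebraic group is to determine the varieties on which it acts. For these groups, as far as we know, it has been treated only for varieties of small dimension. In 2013, H.~Kraft and I.~Stampfli \cite{KS} showed that an automorphism of $\Aut(\C^n)$ is inner on the tame subgroup, up to a field automorphism. H.~Kraft \cite{Kr1} then proved that every non-trivial endomorphism of the ind-group $\SAut(\C^n)$ is a conjugation. For the Cremona group of rank $n$, actions in dimension at most $n$ were studied by S.~Cantat \cite{Ca}. In 2018, C.~Urech \cite{Ur} classified the algebraic actions in dimension $n+1$ of its subgroup generated by linear and monomial maps.

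Differential topology indicates what to expect in higher dimensions. A diffeomorphism group acts on the spaces of finite configurations of points, and on the natural bundles over them, that is, the bundles associated with jets of frames. In 2023, L.~Chen and K.~Mann \cite{CM} described the orbits of its actions on finite-dimensional manifolds in these terms.

For polynomial automorphisms of the plane this picture is wrong. In 2000, Yu.~Berest and G.~Wilson \cite{BW} showed that $\SAut(\C^2)$ acts transitively on every Calogero--Moser space, and these actions are doubly and even infinitely transitive \cite{BEE,Ku}. They exist because plane automorphisms lift to the free associative algebra, whose automorphism group has a larger Lie algebra (see \cite{FK}). This example shows where the difficulty lies. The one-parameter subgroups of an action define vector fields, but there is no reason for these to satisfy the relations which hold among the vector fields on $\C^n$.

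In this article, we solve the problem for all $n\geq 3$ for the tame subgroup $G\subset\SAut(\C^n)$. We allow birational actions on varieties of any dimension, and assume only that $\SL_n(\C)$ acts algebraically. The natural bundles again do not suffice, but they fail in exactly one way: a jet of a frame has to be supplemented by a jet of a $2$-form. Our main result states that every non-trivial action is birationally conjugate to a bundle associated with such extended frames at finitely many points, and that the fibre of this bundle is a complete invariant. In particular, every such action can be made regular and then extended to the wild automorphisms.

Let us explain the method. We first show that the vector fields of an action always satisfy the relations of a Lie algebra $\fg$, an extension of the divergence-free vector fields by the closed $2$-forms. Its cocycle is the multi-dimensional Virasoro cocycle of T.~Larsson \cite{La} (see also \cite{EM}), and the argument is an analogue of C.~Kassel's computation \cite{Ka} for current algebras. Next we show that a subalgebra of finite codimension in $\fg$ is defined by conditions on finitely many jets, in the spirit of \cite{Gr}. Finally we integrate. The extension of the group of formal coordinate changes by closed $2$-forms is known from the theory of chiral differential operators (see \cite{GGW}). What produces the new actions is that it splits over the abstract group $\SAut(\C^n)$, although the splitting is not a morphism of ind-groups.

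The plan is the following. Section 1 contains the construction of the actions and the statement of the main result. In Section 2, we pass from actions of $G$ to actions of $\fg$. Subalgebras of finite codimension are studied in Section 3, and the main theorem is proved in Section 4.

\section{Actions of the tame group}

In this section, we construct a family of actions of $\SAut(\C^n)$ and state that they exhaust the algebraic actions of its tame subgroup. Varieties are defined over $\C$, and $n\geq 3$ throughout.

\subsection{Algebraic actions}

Set $V=\C^n$ and $A=\C[x_1,\dots,x_n]$. For a polynomial map or vector field $u=(u_1,\dots,u_n)$, we write $Du=(\partial_ju_i)_{i,j}$. Let $G\subset \SAut(V)$ be the group generated by the elementary automorphisms $x_i\mapsto x_i+f$, where $f\in A$ does not involve $x_i$. It is the group of tame automorphisms with Jacobian $1$, and it contains $\SL_n=\SL_n(\C)$.

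We regard $\xi\in V$ as a constant vector field. A \textbf{shear} is a vector field
\[ a^p\xi \qquad (a\in V^*,\ \xi\in V,\ a(\xi)=0,\ p\geq 0). \]
Since powers of linear forms span a polynomial ring, the flows of shears generate $G$.

Let $X$ be an irreducible variety and $\rho:G\to\Bir(X)$ a homomorphism. We say that a connected algebraic subgroup $U\subset G$ \textbf{acts algebraically} if there is a rational map $U\times X\dashrightarrow X$ which induces $\rho(g)$ for all $g$ in a dense open subset of $U$. By Weil's regularization theorem, a rational action of an algebraic group is regular on some birational model; neither the group nor the variety has to be irreducible for this \cite{We,Kr2}. The next definition follows \cite{Ur}.

\begin{defn}
An \textbf{algebraic action} of $G$ is a homomorphism $\rho:G\to\Bir(X)$ such that $\SL_n$ acts algebraically. Two actions are \textbf{conjugate} if they are intertwined by a birational map.
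\end{defn}

Suppose that $U$ acts algebraically, and view its Lie algebra as a space of vector fields on $V$. For $u$ in this Lie algebra, let $u_X\in\Der\C(X)$ be the velocity field of $s\mapsto\rho(\exp su)$. The map $u\mapsto u_X$ is a homomorphism on the Lie algebra of $U$, and $(g_*u)_X=\rho(g)_*u_X$ for $g\in G$.

\begin{lemma}\label{lem_flow}
Let $(\gamma_s)_{s\in\C}$ be a rational action of the additive group on $X$, with velocity field $\delta$.
\begin{enumerate}
\item A dominant rational map which intertwines the velocity fields of two such actions is equivariant. In particular, $f\in\C(X)$ is invariant if and only if $\delta f=0$.
\item A $\C(X)$-subspace of $\Der\C(X)$ is stable under all $\gamma_s$ if and only if it is stable under $\ad\delta$.
\item If $\delta'\in\Der\C(X)$ is killed by a power of $\ad\delta$, then $\gamma_s^*\delta'=e^{s\ad\delta}\delta'$.
\end{enumerate}
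\end{lemma}

\begin{proof}
On a regular model one sees that $\gamma_s^*f$ and $\gamma_s^*\delta'$ are rational in $s$ and regular at $s=0$, with Taylor series $e^{s\delta}f$ and $e^{s\ad\delta}\delta'$. A rational function of $s$ has zero Taylor series if and only if it vanishes for general $s$. This gives the statements for general $s$, and the group law gives them for all $s$.
\end{proof}

\subsection{A $2$-form attached to a polynomial matrix}

For invertible matrices of functions, set
\[ \alpha(M,N)=\tr\big(M^{-1}dM\wedge dN\,N^{-1}\big),\qquad
\tau(M)=-\tfrac13\tr\big((M^{-1}dM)^3\big). \]
These forms satisfy the Polyakov--Wiegmann identities
\begin{equation}\label{eq_PW}
\begin{split}
\alpha(M,N)+\alpha(MN,Q)&=\alpha(N,Q)+\alpha(M,NQ),\\
\tau(MN)&=\tau(M)+\tau(N)+d\alpha(M,N).
\end{split}
\end{equation}
Both follow from $(MN)^{-1}d(MN)=N^{-1}(M^{-1}dM+dN\,N^{-1})N$ and the Maurer--Cartan equations.

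Let $R$ be a polynomial ring over $\C$ in finitely many variables, and $\SL(R)=\bigcup_k\SL_k(R)$. We use two classical facts \cite[III.5 and V.6]{Wb}. The Steinberg group $\St(R)$ is the universal central extension of the perfect group generated by the elementary matrices, with kernel $K_2(R)$. Moreover, $K_i(\C)\to K_i(R)$ is an isomorphism for $i=1,2$. In particular, the elementary matrices generate $\SL(R)$.

\begin{lemma}\label{lem_omega}
There is a unique map $\omega:\SL(R)\to\Omega^2_{R/\C}$ such that
\[ \omega(MN)=\omega(M)+\omega(N)+\alpha(M,N). \]
It commutes with $\C$-algebra homomorphisms between polynomial rings and satisfies $d\omega(M)=\tau(M)$. It vanishes on $\SL(\C)$ and on all $\SL(\C)$-conjugates of elementary matrices.
\end{lemma}

\begin{proof}
By \eqref{eq_PW}, the rule $(M,B)(N,B')=(MN,B+B'+\alpha(M,N))$ makes $\SL(R)\times\Omega^2_{R/\C}$ a central extension of $\SL(R)$. It receives a homomorphism from $\St(R)$ over $\SL(R)$. Since $\alpha$ vanishes on constant matrices, the second component of this homomorphism is additive on the perfect group $\St(\C)$, hence zero there. As $K_2(R)=K_2(\C)$, the homomorphism factors through $\SL(R)$. This defines $\omega$.

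Uniqueness, functoriality and the equality $d\omega=\tau$ hold for a common reason: in each case, the difference of the two sides is a homomorphism from the perfect group $\SL(R)$ to an abelian group.

By construction $\omega=0$ on $\SL(\C)$, so $\omega$ is invariant under conjugation by $\SL(\C)$. On upper unitriangular matrices $\alpha$ vanishes, so $\omega$ is additive there and kills the commutator $e_{13}(f)=[e_{12}(f),e_{23}(1)]$. Every elementary matrix is $\SL(\C)$-conjugate to one of these.
\end{proof}

\subsection{Extended frames}\label{sect_frames}

We grade differential forms on $V$ by $\deg x_i=\deg dx_i=1$. For $r\geq1$, an \textbf{extended frame of order $r$} is a pair $(\varphi,B)$, where $\varphi:V\to V$ is a polynomial map taken modulo terms of degree $>r+1$, and $B$ is a $2$-form taken modulo terms of degree $>r$, such that
\[ \det D\varphi\equiv 1,\qquad dB\equiv\tau(D\varphi) \]
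modulo terms of degree $>r$. Let $P_r$ be the affine scheme of these pairs, and let $H_r\subset P_r$ be defined by $\varphi(0)=0$. For $(\varphi,B)\in P_r$ and $(\psi,B')\in H_r$, set
\begin{equation}\label{eq_product}
(\varphi,B)\cdot(\psi,B')=\big(\varphi\circ\psi,\ \psi^*B+B'+\alpha(D\varphi\circ\psi,D\psi)\big).
\end{equation}
By the chain rule and \eqref{eq_PW}, $H_r$ is a group with unit $e=(\id,0)$, and it acts on $P_r$ from the right. Translating $\varphi$ gives $P_r\cong V\times H_r$. Thus $P_r$ is smooth, and $(\varphi,B)\mapsto\varphi(0)$ makes it a principal $H_r$-bundle over $V$.

The kernel of $H_r\to\SL_n$, $(\psi,B)\mapsto D\psi(0)$, is unipotent, as one sees by filtering it by degree. Hence $H_r$ is a semi-direct product of $\SL_n$ and a unipotent group. The pairs $(\id,B)$ with $dB=0$ form a normal subgroup $N_r$, which is non-trivial for $r\geq2$. The quotient $H_r/N_r$ is the usual group of $(r+1)$-jets of volume-preserving maps fixing $0$.

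\begin{lemma}\label{lem_action}
The formula
\begin{equation}\label{eq_action}
g\cdot(\varphi,B)=\big(g\circ\varphi,\ \varphi^*\omega(Dg)+B+\alpha(Dg\circ\varphi,D\varphi)\big)
\end{equation}
defines an action of $\SAut(V)$ on $P_r$ by automorphisms. It commutes with $H_r$, covers the action on $V$, and is algebraic on $\SL_n$.
\end{lemma}

\begin{proof}
The right hand side is the product \eqref{eq_product} of the pair $(g,\omega(Dg))$ with $(\varphi,B)$. Lemma \ref{lem_omega} gives $d\omega(Dg)=\tau(Dg)$ and
\[ \omega(D(g\circ h))=h^*\omega(Dg)+\omega(Dh)+\alpha(Dg\circ h,Dh). \]
So $g\mapsto(g,\omega(Dg))$ is multiplicative, and the claims follow from the associativity of \eqref{eq_product}. For $g\in\SL_n$ we simply have $g\cdot(\varphi,B)=(g\varphi,B)$.
\end{proof}

For $m\geq1$, let $\Conf_m$ be the variety of $m$-element subsets of $V$. Let $P_{r,m}\subset (P_r)^m$ consist of the tuples of frames at pairwise distinct points. It is a principal bundle over $\Conf_m$ with group
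\[ H_{r,m}=(H_r)^m\rtimes \mathfrak S_m. \]
By an \textbf{$H_{r,m}$-fibre} we mean a smooth quasi-projective variety $F$ with a regular action of $H_{r,m}$ which is transitive on the set of components of $F$. We set
\[ X(F)=(P_{r,m}\times F)/H_{r,m}. \]
Since $P_r\to V$ is a trivial bundle, this is the quotient of a quasi-projective variety by $\mathfrak S_m$. It is an irreducible variety, fibred over $\Conf_m$ with fibre $F$. The group $\SAut(V)$ acts on it by automorphisms, and the restriction to $G$ is an algebraic action.

Truncation makes $F$ an $H_{r',m}$-fibre for all $r'\geq r$ without changing $X(F)$. We call $X(F)$ a \textbf{natural bundle} if $(N_r)^m$ acts trivially on $F$. Configuration spaces, tensor bundles and jet bundles are natural.

\subsection{Main result}

We can now state the classification.

\begin{thm}\label{thm_main}
Let $n\geq3$. Every non-trivial algebraic action of $G$ on an irreducible variety is conjugate to the action on $X(F)$, for some $r,m\geq1$ and some $H_{r,m}$-fibre $F$.

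Moreover, for an $H_{r,m}$-fibre $F$ and an $H_{r,m'}$-fibre $F'$, the actions on $X(F)$ and $X(F')$ are conjugate if and only if $m=m'$ and there is an $H_{r,m}$-equivariant birational map $F\dashrightarrow F'$.
\end{thm}

\begin{cor}\label{cor_main}
Let $n\geq3$.
\begin{enumerate}
\item Every non-trivial algebraic action of $G$ is conjugate to the restriction of a faithful action of $\SAut(V)$ by automorphisms.
\item The group $\SAut(V)$ acts by polynomial automorphisms on the affine space $X(H_2/\SL_n)$ of dimension $\frac12 n(n^2+2n-1)$. The restriction to $G$ is an algebraic action which is not conjugate to a natural bundle, and the action of $\SAut(V)$ is not given by a morphism of ind-groups.
\item If an algebraic action of $G$ by automorphisms on a variety $X$ of positive dimension is doubly transitive, then $X$ is equivariantly isomorphic to $V$.
\end{enumerate}
\end{cor}

The proofs are given in Section \ref{sect_proof}.

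\begin{rem}
The Calogero--Moser spaces show that (3), and with it the theorem, fails for $n=2$ \cite[Theorem 1]{BEE}. The hypothesis on $\SL_n$ cannot be omitted, since an action can be twisted by an automorphism of the field $\C$. For an action of the whole group $\SAut(V)$, the theorem describes the restriction to $G$; we do not claim that the extension in (1) is unique.
\end{rem}

\section{The Lie algebra of an algebraic action}

In this section, we fix an algebraic action $\rho$ of $G$ on $X$ and show that the fields $u_X$ come from an action of a Lie algebra $\fg$ which does not depend on $X$.

\subsection{Lie algebra $\fg$}

Let $\fs$ be the Lie algebra of divergence-free polynomial vector fields, and let $\fs_d$ ($d\geq-1$) consist of those with homogeneous coefficients of degree $d+1$. It is well known that $\fs_d$ is an irreducible $\SL_n$-module. In particular, shears span $\fs$. Let $\cZ=\bigoplus_{d\geq2}\cZ_d$ be the space of closed polynomial $2$-forms, graded as in \S\ref{sect_frames}. For $u,v\in\fs$, set
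\[ \kappa(u,v)=\tr(dDu\wedge dDv)=\sum_{i,j}d(\partial_ju_i)\wedge d(\partial_iv_j). \]
This is a $2$-cocycle \cite{La}, so $\fg=\fs\oplus\cZ$ is a Lie algebra with bracket
\[ [u+B,v+B']_\fg=[u,v]+\kappa(u,v)+L_uB'-L_vB, \]
where $L_u$ is the Lie derivative. It is graded by $\fg_d=\fs_d\oplus\cZ_d$. For shears we have
\[ \kappa(a^{p}\xi,b^{q}\eta)=pq\,b(\xi)a(\eta)\,d(a^{p-1})\wedge d(b^{q-1}). \]
Hence the values of $\kappa$ span $\cZ$, and shears generate $\fg$.

\subsection{Triangular subalgebras}

We call the $\SL_n$-conjugates of
\[ \fu=\bigoplus_{i=1}^n\C[x_1,\dots,x_{i-1}]\,\partial_i\subset\fs \]
the \textbf{triangular subalgebras}. Each of them is spanned by shears and contains the constant fields.

\begin{lemma}\label{lem_triangular}
Every triangular subalgebra is an increasing union of Lie algebras of subgroups which act algebraically. Hence $u\mapsto u_X$ is defined on it and is a homomorphism.
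\end{lemma}

\begin{proof}
It is enough to treat $\fu$. Let $u=x^\mu\partial_i\in\fu$ be a monomial field. Choose $j\neq i$, and let $t(z)\in\SL_n$ multiply $x_i$ by $z$ and $x_j$ by $z^{-1}$. Then
\[ t(z)\exp(u)\,t(z)^{-1}=\exp(z^ku),\qquad k=1+\mu_j. \]
Thus $z\mapsto\rho(\exp z^ku)$ is induced by a rational map $\C^*\times X\dashrightarrow X$. This map is invariant under the $k$-th roots of unity, so it is rational in $z^k$. Therefore $\exp(\C u)$ acts algebraically.

Give $x_i$ the weight $l^i$, where $l\geq1$. The automorphisms $(x_i+f_i(x_1,\dots,x_{i-1}))_i$ with $f_i$ of weighted degree at most $l^i$ form a unipotent group. As a variety it is the product, in a suitable order, of the groups $\exp(\C u)$ with $u$ monomial which it contains. So it acts algebraically. The Lie algebras of these groups increase with $l$ and exhaust $\fu$.
\end{proof}

\begin{lemma}\label{lem_linear}
There is a linear map $\theta:\fs\to\Der\C(X)$ such that $\theta(u)=u_X$ for all shears $u$.
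\end{lemma}

\begin{proof}
Let $y\in\fsl_n=\fs_0$ act on $\Der\C(X)$ by $\ad y_X$. Take the Chevalley generators $e_i=x_i\partial_{i+1}$ and $f_i=x_{i+1}\partial_i$. The highest weight vector of $\fs_d$ is $v=x_1^{d+1}\partial_n$; let $(\lambda_1,\dots,\lambda_{n-1})$ be its weight. By \cite[\S21.4]{Hu}, the module $\fs_d$ is presented by one generator $v$ of this weight and the relations
\[ e_iv=0,\qquad f_i^{\lambda_i+1}v=0. \]

The field $v_X$ has the same weight as $v$, because $\rho(t)_*v_X=(t_*v)_X$ for diagonal $t\in\SL_n$. The fields $e_i$ and $v$ lie in $\fu$. As $n\geq3$, the indices can be reordered so that $i+1$ precedes $i$ and $1$ precedes $n$. So $f_i$ and $v$ also lie in a common triangular subalgebra. By Lemma \ref{lem_triangular}, $v_X$ satisfies the above relations.

We obtain an $\fsl_n$-homomorphism $\theta:\fs_d\to\Der\C(X)$ with $\theta(v)=v_X$. By Lemma \ref{lem_flow}(3) it commutes with the root subgroups, hence with $\SL_n$. Every shear in $\fs_d$ is a multiple of an $\SL_n$-translate of $v$, which proves the claim.
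\end{proof}

\subsection{From actions of $G$ to actions of $\fg$}

The map $\theta$ is a homomorphism on each triangular subalgebra. We measure its defect on $\fs$ by
\[ c(u,v)=[\theta(u),\theta(v)]-\theta([u,v]). \]

\begin{lemma}\label{lem_beta}
There is a skew-symmetric bilinear map $\beta:A\times A\to\Der\C(X)$ such that, in any linear coordinates,
\begin{equation}\label{eq_beta}
c(u,v)=\sum_{i,j}\beta(\partial_ju_i,\partial_iv_j)\qquad(u,v\in\fs).
\end{equation}
\end{lemma}

\begin{proof}
Let $u=a^p\xi$ and $v=b^q\eta$ be shears with $p,q\geq1$ and with $a,b$ linearly independent. If $b(\xi)=0$, then $u$ and $v$ are both triangular in coordinates $(b,a,\dots)$, so $c(u,v)=0$. The same holds if $a(\eta)=0$. Since $c(u,v)$ is bilinear in $(\xi,\eta)\in\ker a\times\ker b$, we get
\[ c(a^p\xi,b^q\eta)=pq\,b(\xi)a(\eta)\,\beta_{p,q}(a,b). \]
The function $\beta_{p,q}$ takes values in the finite-dimensional span of $c(\fs_{p-1},\fs_{q-1})$. It is regular on the set of independent pairs, because locally one can choose $\xi,\eta$ depending regularly on $(a,b)$ with $b(\xi)=a(\eta)=1$.

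The dependent pairs have codimension $n-1\geq2$. So $\beta_{p,q}$ is a polynomial, of bidegree $(p-1,q-1)$, and we may write $\beta_{p,q}(a,b)=\beta(a^{p-1},b^{q-1})$ with $\beta$ bilinear. The map $\beta$ is skew-symmetric because $c$ is. Formula \eqref{eq_beta} now holds for the shears considered, and by density for dependent $a,b$ as well. Both sides vanish if $u$ or $v$ is constant. Since shears span $\fs$, the formula holds in general. Its right hand side is a trace, so it does not depend on the linear coordinates.
\end{proof}

\begin{lemma}\label{lem_jacobi}
For all $f,g,h\in A$ and $u\in\fs$, we have
\begin{gather}
\beta(f,gh)+\beta(g,hf)+\beta(h,fg)=0,\label{eq_cyclic}\\
[\theta(u),\beta(g,h)]=\beta(u(g),h)+\beta(g,u(h)).\label{eq_equiv}
\end{gather}
\end{lemma}

\begin{proof}
By linearity, we may take for $f,g,h$ powers of linear forms, and for $u$ a shear $f\xi$. By density, we may assume that the three forms are independent. After a change of coordinates, $f=f(x_1)$, $g=g(x_2)$, $h=h(x_3)$ and $\xi_1=0$. Let $\tilde f,\tilde g,\tilde h$ be primitives of these polynomials in one variable. The Jacobi identities in $\fs$ and in $\Der\C(X)$ give
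\begin{equation}\label{eq_jacobi}
\sum_{\mathrm{cyclic}}\big([\theta(u),c(v,w)]+c(u,[v,w])\big)=0\qquad(u,v,w\in\fs).
\end{equation}

First take $u=\tilde f\partial_2$, $v=\tilde g\partial_3$ and $w=\tilde h\partial_1$. By \eqref{eq_beta}, $c$ vanishes on each pair of these fields. Also $[v,w]=\tilde gh\,\partial_1$, so $c(u,[v,w])=\beta(f,gh)$. Hence \eqref{eq_jacobi} is \eqref{eq_cyclic}.

Next take $u=f\xi$, $v=\tilde g\partial_3$ and $w=\tilde h\partial_2$. As $u$ depends only on $x_1$, we have $c(u,z)=0$ for every field $z$ with $z_1=0$. This applies to $z=v$, $w$ and $[v,w]$. Further, $[w,u]=-\xi_3fh\,\partial_2$ and $[u,v]=\xi_2fg\,\partial_3$, so
\[ c(v,w)=\beta(g,h),\quad c(v,[w,u])=-\beta(g,u(h)),\quad c(w,[u,v])=\beta(h,u(g)). \]
Hence \eqref{eq_jacobi} is \eqref{eq_equiv}.
\end{proof}

\begin{thm}\label{thm_theta}
For every algebraic action of $G$ on $X$, there is a unique Lie algebra homomorphism $\theta=\theta_X:\fg\to\Der\C(X)$ such that $\theta(u)=u_X$ for all shears $u$.
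\end{thm}

\begin{proof}
By \eqref{eq_cyclic} and skew-symmetry, $\beta(f,gh)=\beta(fg,h)+\beta(fh,g)$ and $\beta(1,h)=0$. So $f\,dg\mapsto\beta(f,g)$ is well defined on $\Omega^1_{A/\C}/dA$, which $d$ identifies with $\cZ$. We extend $\theta$ to $\fg$ by
\[ \theta(df\wedge dg)=\beta(f,g). \]
Then \eqref{eq_beta} says that $[\theta(u),\theta(v)]=\theta([u,v]+\kappa(u,v))$, and \eqref{eq_equiv} says that $[\theta(u),\theta(B)]=\theta(L_uB)$. Consequently
\[ [c(u,v),\theta(B)]=\theta\big([L_u,L_v]B-L_{[u,v]}B\big)=0. \]
As the elements $c(u,v)$ span $\theta(\cZ)$, this subspace is abelian. Thus $\theta$ is a homomorphism. It is unique because shears generate $\fg$.
\end{proof}

For the same reason, an equivariant dominant rational map $X\dashrightarrow X'$ intertwines $\theta_X$ and $\theta_{X'}$.

\section{Subalgebras of finite codimension}

In this section, we attach a finite subset of $V$ to a subalgebra of finite codimension in $\fg$, and apply this to the generic isotropy algebra of an action.

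\subsection{Local functionals}\label{sect_local}

Let $\K\supset\C$ be an algebraically closed field. In this subsection $V$, $A$ and $\fg$ are taken over $\K$.

For $p\in V$, let $T_p=\exp(\ad p)$ be the automorphism of $\fg$ which substitutes $x+p$ for $x$. For a finite set $S\subset V$, put
\[ \fg(S,r)=\{w\in\fg\mid T_pw\in\fg_{>r}\text{ for all }p\in S\}. \]
A linear functional on $\fg$ is \textbf{local} if it kills some $\fg(S,r)$. A linear functional on a free $A$-module $\cM$ of finite rank is \textbf{local} if it kills $I\cM$ for an ideal $I$ of finite codimension.

Contraction with the volume form identifies $\fs$ with the space of closed $(n-1)$-forms. Thus we have a surjection
\[ d:\cM=\Omega^{n-2}\oplus\Omega^1\longrightarrow\fs\oplus\cZ=\fg, \]
which commutes with translations and lowers the degree of the coefficients by one.

\begin{lemma}\label{lem_interp}
\begin{enumerate}
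\item The map $\fg/\fg(S,r)\to\bigoplus_{p\in S}\fg/\fg_{>r}$ given by the $T_p$ is bijective.
\item If $\xi\in V$ is non-zero, then $\ad\xi:\fg_{k+1}\to\fg_k$ is surjective for all $k$.
\item If $\lambda\in\fg^*$ and $\lambda\circ d$ is local on $\cM$, then $\lambda$ is local.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from the corresponding facts for $\cM$: the Chinese remainder theorem, and the surjectivity of a directional derivative.

For (3), choose $S$ and $k$ such that $\lambda\circ d$ kills all $\mu\in\cM$ vanishing to order $k$ on $S$. Let $d\mu\in\fg(S,r)$ with $r$ large. In the Taylor expansion of $\mu$ at $p\in S$, the homogeneous terms with coefficients of degree $<k$ are closed. They are exact, since $n-2\geq1$. By the Chinese remainder theorem, we can subtract from $\mu$ an exact element so that the difference vanishes to order $k$ on $S$. Hence $\lambda(d\mu)=0$.
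\end{proof}

By (1), a local functional has a unique expression as a finite sum
\[ \lambda=\sum_p\lambda_p\circ T_p,\qquad \lambda_p=\sum_k\lambda_{p,k},\quad\lambda_{p,k}\in\fg_k^*. \]
Its \textbf{support} is the set of $p$ with $\lambda_p\neq0$.

Fix $i\neq j$ and set $\{f,g\}=\partial_if\,\partial_jg-\partial_jf\,\partial_ig$. The next lemma recovers the product of $A$ from this bracket by a finite difference. That difference is a first order analogue of the differentiators of \cite{BF}. For their use with Poisson brackets, and for the cancellation of coprime factors, compare \cite[\S\S2.2, 3.1]{BI}.

\begin{lemma}\label{lem_diff}
Let $\ell\in A^*$. If the bilinear form $\ell(\{f,g\})$ has finite rank, then $\ell$ is local.
\end{lemma}

\begin{proof}
We have
\[ \{x_if,g\}-\{f,x_ig\}=\partial_j(fg). \]
So the form $\ell(\partial_j(fg))$ has finite rank. Its radical is an ideal of finite codimension, killed by $\ell\circ\partial_j$. Thus $\ell\circ\partial_j$ is local, and by symmetry so is $\ell\circ\partial_i$.

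Encode a functional by the series $\hat\ell=\ell(e^{a_1x_1+\dots+a_nx_n})\in\K[[a_1,\dots,a_n]]$. Local functionals correspond to the finite sums $\sum_pQ_p(a)e^{a(p)}$ with polynomial coefficients $Q_p$, and these coefficients are unique. We have shown that
\[ a_j\hat\ell=\sum_pQ_pe^{a(p)},\qquad a_i\hat\ell=\sum_pQ'_pe^{a(p)}. \]
Hence $a_iQ_p=a_jQ'_p$. So $a_j$ divides every $Q_p$, and $\ell$ is local.
\end{proof}

\begin{prop}\label{prop_local}
A subalgebra $\fh\subset\fg$ of finite codimension contains some $\fg(S,r)$.
\end{prop}

\begin{proof}
It suffices to show that each $\lambda\in\fh^\perp$ is local. The form $\lambda([\cdot,\cdot]_\fg)$ vanishes on $\fh\times\fh$, so it has finite rank. Let $i,j,l$ be distinct, and let $\Delta_f=\{f,\cdot\}\in\fs$. Then
\[ [\Delta_f,\,dg\wedge dx_l]_\fg=d\{f,g\}\wedge dx_l,\qquad
[\Delta_f,\Delta_g]_\fg=\Delta_{\{f,g\}}+\kappa(\Delta_f,\Delta_g). \]
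By the first formula and Lemma \ref{lem_diff}, the functional $f\mapsto\lambda(df\wedge dx_l)$ is local for each $l$. By Lemma \ref{lem_interp}(3), the functional $\lambda|_\cZ$, extended by zero on $\fs$, is local. Therefore $\lambda\circ\kappa$ has finite rank.

The second formula and Lemma \ref{lem_diff} now show that $f\mapsto\lambda(\Delta_f)$ is local for all $i,j$. Up to sign, the maps $f\mapsto\Delta_f$ are the components of $d:\Omega^{n-2}\to\fs$. So $\lambda$ is local by Lemma \ref{lem_interp}(3).
\end{proof}

\subsection{The support of an action}\label{sect_support}

Consider a non-trivial algebraic action of $G$ on $X$. Let $\K$ be an algebraic closure of $\C(X)$. Each $\theta(w)$ extends uniquely to a derivation of $\K$. Let
\[ \fh=\ker(\K\otimes\fg\longrightarrow\Der_\C\K) \]
be the kernel of the $\K$-linear extension of $\theta$. Its codimension is at most $\dim X$, and it is positive since the action is non-trivial.

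We identify functionals on $\K\otimes\fg$ with $\C$-linear maps $\fg\to\K$. Then $\fh^\perp$ is spanned by the functionals $\lambda^f:v\mapsto\theta(v)f$ with $f\in\K$. For $w\in\fg$, put
\[ \nabla_w\lambda=\theta(w)\circ\lambda-\lambda\circ\ad w. \]
This operator satisfies the Leibniz rule over $\K$, and $\nabla_w\lambda^f=\lambda^{\theta(w)f}$. So it preserves $\fh^\perp$. If $w=\sum f_i\otimes w_i\in\fh$ and $\lambda\in\fh^\perp$, then $\lambda\circ\ad w=-\sum f_i\nabla_{w_i}\lambda$ lies in $\fh^\perp$. Hence $\fh$ is a subalgebra, and Proposition \ref{prop_local} applies.

The \textbf{support of the action} is the union $S\subset\K^n$ of the supports of the elements of $\fh^\perp$. It is finite, non-empty and stable under the Galois group of $\K/\C(X)$. Moreover, $\fh\supset\fg(S,r)$ for some $r\geq1$.

\begin{prop}\label{prop_support}
Let $m=|S|$. The point $S\in\Conf_m(\C(X))$ defines a dominant $G$-equivariant rational map $\pi:X\dashrightarrow\Conf_m$.
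\end{prop}

\begin{proof}
Let $u\in\fs$ and $\delta=\theta(u)$. We first show that
\begin{equation}\label{eq_move}
\delta(p)=u(p)\qquad\text{for all }p\in S,
\end{equation}
where $\delta$ is applied to the coordinates of $p$. Choose $\lambda\in\fh^\perp$ and $k$ with $\lambda_{p,k}\neq0$ and with $k$ as large as possible. For $v\in\fg$ we have $\delta(T_pv)=[\delta(p),T_pv]_\fg$. It follows that
\[ (\nabla_u\lambda)_p=\lambda'_p+\lambda_p\circ\ad\big(\delta(p)-T_pu\big), \]
where $\lambda'_p$ is obtained by applying $\delta$ to the coefficients of $\lambda_p$. The component on $\fg_{k+1}$ is $\lambda_{p,k}\circ\ad\xi$, with $\xi=\delta(p)-u(p)$. It vanishes by the maximality of $k$. Lemma \ref{lem_interp}(2) gives $\xi=0$, which is \eqref{eq_move}.

Ordering $S$, we obtain a homomorphism $\C[V^m]\to\K$. By \eqref{eq_move}, it intertwines the diagonal action of $\fs$ with $\theta$. Its kernel defines a subvariety of $V^m$ which is tangent to $\fs$ and meets the set of tuples of distinct points. There $\fs$ spans all tangent spaces, by Lemma \ref{lem_interp}(1). So the kernel is zero and $\pi$ is dominant. By Lemma \ref{lem_flow}(1), $\pi$ commutes with the flows of shears, hence with $G$.
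\end{proof}

\section{Proof of the Main Theorem}\label{sect_proof}

In this section, we prove Theorem \ref{thm_main} and Corollary \ref{cor_main}. We write $P=P_{r,m}$ and $H=H_{r,m}$.

\subsection{The action of $\fg$ on extended frames}

\begin{lemma}\label{lem_frames}
The fields $\theta_P(w)$ are regular. At a point of $P$ lying over $S\in\Conf_m$, evaluation maps $\fg$ onto the tangent space, with kernel $\fg(S,r)$. The same holds over any algebraically closed extension of $\C$.
\end{lemma}

\begin{proof}
First let $m=1$. We linearize the equations of $P_r$ at $e$. Since $\tau(D\varphi)$ is cubic in $dD\varphi$, the tangent space consists of the truncated pairs $(u,B)$ with $\operatorname{div}u=0$ and $dB=0$. That is, $T_eP_r=\fg/\fg_{>r}$.

The flow of a shear $u$ is $\id+su$. Its Jacobian matrix is $\SL_n$-conjugate to an elementary matrix, so $\omega$ vanishes on it. By \eqref{eq_action},
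\[ \theta(u)_{(\varphi,B)}=\Big(u\circ\varphi,\ \tr\big(d(Du\circ\varphi)\wedge d(D\varphi)\,(D\varphi)^{-1}\big)\Big). \]
By linearity this holds for all $u\in\fs$. Since $d(D\varphi)$ vanishes at $e$, we find, up to truncation,
\[ \theta(u)_e=(u,0),\qquad [\theta(u),\theta(v)]_e=\big([u,v],\ \kappa(v,u)-\kappa(u,v)\big). \]
As the values of $\kappa$ span $\cZ$, this gives
\begin{equation}\label{eq_value}
\theta(u+B)_e=(u,-2B)\bmod\fg_{>r}.
\end{equation}
The lemma follows at the point $e$. The fields $\theta(w)$ are $H_r$-invariant, and $\theta$ commutes with translations by Lemma \ref{lem_flow}(3). So it follows at every point of $P_r$. The case of general $m$ follows from Lemma \ref{lem_interp}(1).
\end{proof}

Consequently, $P$ has no proper non-empty closed subvariety which is tangent to $\theta_P(\fg)$. In particular, it has none which is $G$-stable. Both statements remain true after an algebraically closed extension of the ground field.

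\subsection{A product decomposition}

\begin{prop}\label{prop_product}
Let $Y$ be an irreducible variety with an algebraic action of $G$ and an equivariant dominant rational map to $P$. Suppose that the $\C(Y)$-span $\cF$ of $\theta_Y(\fg)$ has dimension $\nu=\dim P$. Let $F_0$ be a variety with function field $\C(Y)^G$. Then $Y\dashrightarrow P\times F_0$ is birational.
\end{prop}

\begin{proof}
Put $E=\C(Y)$ and $k=E^G$. By Lemma \ref{lem_flow}(1), $k$ is the field of first integrals of the foliation $\cF$. In particular, $k$ is algebraically closed in $E$.

We first show that $E/k$ has transcendence degree at most $\nu$. By Lemma \ref{lem_flow}(2), $\cF$ is $G$-stable. The $G$-translates of the fields $u_Y$, with $u$ a shear, span a $G$-stable subspace of $\cF$. By the same lemma this subspace is stable under all $\ad u_Y$, so it equals $\cF$. Hence we can choose conjugates $\gamma^1,\dots,\gamma^\nu$ of flows of shears whose velocity fields form a basis of $\cF$.

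For general $y\in Y$, the rational map
\[ \C^\nu\dashrightarrow Y,\qquad s\longmapsto\gamma^1_{s_1}\cdots\gamma^\nu_{s_\nu}\,y \]
is an immersion at $0$. It is tangent to $\cF$ because $\cF$ is $G$-stable. The closure $O_y$ of its image has dimension $\nu$, and it is the Zariski closure of the local leaf through $y$. Therefore the rational map $y\mapsto O_y$, with values in the Chow variety of a projective model of $Y$, is constant along the leaves. Since $y\in O_y$, its general fibres have dimension at most $\nu$. Its coordinates belong to $k$, which proves the bound.

Let $\bar k$ be an algebraic closure of $k$. Then $E'=\bar k\otimes_kE$ is a field, on which $G$ and $\fg$ act $\bar k$-linearly. The closure of the image of $\operatorname{Spec}E'\to P_{\bar k}$ is tangent to $\theta_P(\fg)$, so it is all of $P_{\bar k}$. Thus $E'$ contains $\bar k(P)$, and it is a finite extension by the bound above.

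The group $G$ acts on the normalization of $P_{\bar k}$ in $E'$. The branch locus is a proper closed $G$-stable subset of $P_{\bar k}$, so it is empty. Hence the normalization is a connected finite \'etale cover.

On the other hand, $P$ is the product of $(H_r)^m$ with the complement of a subvariety of codimension at least $2$ in $V^m$. The variety $H_r$ is the product of $\SL_n$ with an affine space. So $P$ is simply connected, and in characteristic zero this persists over $\bar k$. We conclude that $E'=\bar k(P)$, and therefore $E=k(P)$.
\end{proof}

\subsection{Proof of the Main Theorem}

Consider a non-trivial algebraic action on $X$, and take $S$, $r$, $m$ and $\pi$ as in \S\ref{sect_support}. After shrinking $X$, we may assume that $\pi$ is a smooth morphism. The variety
\[ Y=X\times_{\Conf_m}P \]
is a principal $H$-bundle over $X$, and each of its components dominates $X$ and $P$. The group $G$ acts on $Y$ birationally and commutes with $H$. Being generated by divisible subgroups, $G$ has no non-trivial finite quotient. So it preserves each component $Y_0$, and its action on $Y_0$ is algebraic.

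A tangent vector to $Y_0$ is determined by its projections to $X$ and to $P$. At the geometric generic point of $Y_0$, the kernel of $\theta_P$ is $\fg(S,r)$ by Lemma \ref{lem_frames}. It is contained in the kernel of $\theta_X$ by the choice of $r$. So $\theta_{Y_0}$ and $\theta_P$ have the same kernel there, and $\theta_{Y_0}(\fg)$ spans a space of dimension $\dim P$.

We apply Proposition \ref{prop_product} to all the components. This gives a $G$-equivariant birational map
\[ Y\dashrightarrow P\times F \]
over $P$, where $G$ acts trivially on $F$, and the components of $F$ correspond to those of $Y$.

The composition $H\times Y\to Y\dashrightarrow F$ is $G$-invariant. By Lemma \ref{lem_frames}, it is constant along the factor $P$. So it defines a rational action of $H$ on $F$, for which $Y\dashrightarrow P\times F$ is $H$-equivariant. By Weil's theorem, we may assume that this action is regular and that $F$ is smooth. A normal variety with an action of a connected linear algebraic group is covered by stable quasi-projective open sets \cite{Su}. We choose one in each component for the identity component of $H$, and intersect the finitely many $H$-translates of their union. In this way $F$ becomes an $H$-fibre. Dividing by $H$, we obtain a $G$-equivariant birational map $X\dashrightarrow X(F)$.

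It remains to prove uniqueness. Let $X=X(F)$, and let $S'$ be the image in $\Conf_m$ of its generic point. By Lemma \ref{lem_frames},
\[ \fg(S',r)\subset\fh\subset\fg(S',-1). \]
So $S'$ is the support of the action. Hence $m$ and the projection to $\Conf_m$ are preserved by conjugacy. Then so is the birational $(G\times H)$-variety
\[ X(F)\times_{\Conf_m}P\cong P\times F. \]
Its ring of $G$-invariant rational functions is the ring of rational functions on $F$, with its $H$-action. Thus conjugate actions have equivariantly birational fibres. The converse is clear. \qed

\subsection{Proof of Corollary \ref{cor_main}}

(1) The group $\SAut(V)$ acts on $X(F)$ by automorphisms, and it acts faithfully on the base $\Conf_m$.

(2) The variety $X=X(H_2/\SL_n)=P_2/\SL_n$ is the product of $V$ with the unipotent radical of $H_2$. So it is an affine space, of dimension
\[ n+\dim\fs_1+\dim\cZ_2=\tfrac12n^2(n+1)+\tfrac12n(n-1). \]
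The group $N_2$ acts non-trivially on $H_2/\SL_n$. By the uniqueness in Theorem \ref{thm_main}, the action is not conjugate to a natural bundle.

The Lie algebra of the ind-group $\SAut(V)$ is $\fs$, and the differential of a morphism of ind-groups respects brackets \cite{FK}. If $\SAut(V)\to\Aut(X)$ were such a morphism, then $u\mapsto u_X$ would extend from the shears to a homomorphism on $\fs$. This would force $\theta_X(\cZ)=0$, contrary to \eqref{eq_value}.

(3) The domain of definition of $\pi:X\dashrightarrow\Conf_m$ is $G$-stable, so $\pi$ is a morphism. It is surjective, since $G$ is well known to be transitive on $\Conf_m$. It is injective, since a doubly transitive action is primitive. If $m\geq2$, then $G$ is not doubly transitive on $\Conf_m$, because it preserves the number of common points of two configurations. So $m=1$. By Zariski's main theorem, the bijective morphism $\pi:X\to V$ is an isomorphism. \qed

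\begin{thebibliography}{GGW}

\bibitem[BEE]{BEE} Yu.~Berest, A.~Eshmatov and F.~Eshmatov, \textit{Dixmier groups and Borel subgroups}, arXiv:1401.7356.

\bibitem[BW]{BW} Yu.~Berest and G.~Wilson, \textit{Automorphisms and ideals of the Weyl algebra}, Math. Ann. \textbf{318} (2000), 127--147.

\bibitem[BF]{BF} Y.~Billig and V.~Futorny, \textit{Classification of irreducible representations of Lie algebra of vector fields on a torus}, J. Reine Angew. Math. \textbf{720} (2016), 199--216.

\bibitem[BI]{BI} Y.~Billig and K.~Iohara, \textit{Classification of simple cuspidal modules over a lattice Lie algebra of Witt type}, arXiv preprint, 2018.

\bibitem[Ca]{Ca} S.~Cantat, \textit{Morphisms between Cremona groups, and characterization of rational varieties}, Compos. Math. \textbf{150} (2014), 1107--1124.

\bibitem[CM]{CM} L.~Chen and K.~Mann, \textit{Structure theorems for actions of homeomorphism groups}, Duke Math. J. \textbf{172} (2023), 915--962.

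\bibitem[EM]{EM} S.~Eswara Rao and R.~V.~Moody, \textit{Vertex representations for $n$-toroidal Lie algebras and a generalization of the Virasoro algebra}, Comm. Math. Phys. \textbf{159} (1994), 239--264.

\bibitem[FK]{FK} J.-P.~Furter and H.~Kraft, \textit{On the geometry of the automorphism groups of affine varieties}, arXiv:1809.04175.

\bibitem[GGW]{GGW} V.~Gorbounov, O.~Gwilliam and B.~R.~Williams, \textit{Chiral differential operators via Batalin--Vilkovisky quantization}, arXiv:1610.09657.

\bibitem[Gr]{Gr} J.~Grabowski, \textit{Isomorphisms and ideals of the Lie algebras of vector fields}, Invent. Math. \textbf{50} (1978), 13--33.

\bibitem[Hu]{Hu} J.~E.~Humphreys, \textit{Introduction to Lie Algebras and Representation Theory}, Springer, 1972.

\bibitem[Ka]{Ka} C.~Kassel, \textit{K\"ahler differentials and coverings of complex simple Lie algebras extended over a commutative algebra}, J. Pure Appl. Algebra \textbf{34} (1984), 265--275.

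\bibitem[Kr1]{Kr1} H.~Kraft, \textit{Automorphism groups of affine varieties and a characterization of affine $n$-space}, arXiv:1501.06362.

\bibitem[Kr2]{Kr2} H.~Kraft, \textit{Regularization of rational group actions}, arXiv preprint, 2018.

\bibitem[KS]{KS} H.~Kraft and I.~Stampfli, \textit{On automorphisms of the affine Cremona group}, Ann. Inst. Fourier \textbf{63} (2013), 1137--1148.

\bibitem[Ku]{Ku} K.~Kuyumzhiyan, \textit{Infinite transitivity for Calogero--Moser spaces}, arXiv:1807.05723.

\bibitem[La]{La} T.~A.~Larsson, \textit{Central and non-central extensions of multi-graded Lie algebras}, J. Phys. A \textbf{25} (1992), 1177--1184.

\bibitem[Sh]{Sh} I.~R.~Shafarevich, \textit{On some infinite-dimensional groups}, Rend. Mat. e Appl. \textbf{25} (1966), 208--212.

\bibitem[Su]{Su} H.~Sumihiro, \textit{Equivariant completion}, J. Math. Kyoto Univ. \textbf{14} (1974), 1--28.

\bibitem[Ur]{Ur} C.~Urech, \textit{On homomorphisms between Cremona groups}, Ann. Inst. Fourier \textbf{68} (2018), 53--100.

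\bibitem[Wb]{Wb} C.~A.~Weibel, \textit{The $K$-book: An Introduction to Algebraic $K$-theory}, Amer. Math. Soc., 2013.

\bibitem[We]{We} A.~Weil, \textit{On algebraic groups of transformations}, Amer. J. Math. \textbf{77} (1955), 355--391.

\end{thebibliography}

\end{document}
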